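\documentclass[a4paper,10pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\Large Spielman's Laplacian Eigenratio Conjecture Holds\\ for Every Average Degree at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $0=\lambda_1(G)\le\cdots\le\lambda_n(G)$ for the Laplacian spectrum of a graph $G$ with positive edge weights and $dn/2$ edges. A conjecture of Spielman, which goes back to Batson, Spielman and Srivastava, predicts that for fixed $d$,
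$$
\frac{\lambda_2(G)}{\lambda_n(G)}\le\frac{d-2\sqrt{d-1}}{d+2\sqrt{d-1}}+o_n(1).
$$
Ma, Tang, Wang and Zheng recently proved this for unweighted regular graphs, disproved it for a sequence of average degrees tending to $2$, and asked what happens for large $d$. We prove the conjecture for every $d\ge3$, with arbitrary weights and with no assumption on the degrees or on short cycles. The bound is best possible for every integer $d\ge3$, and it remains true with $\lambda_s$ in place of $\lambda_2$ whenever $s=o(n)$. It follows that Ramanujan graphs are asymptotically optimal spectral sparsifiers of the complete graph, which confirms a conjecture of Srivastava and Trevisan. We also show that Spielman's conjecture fails, already for unweighted graphs, for every rational $d\in(2,2.39]$ and on three further intervals, the last of which ends at $2.67$.
\end{abstract}

\section{Introduction}

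Graphs are finite and have no loops or multiple edges. A \emph{weighted graph} $G=(V,E,w)$ carries a weight $w_{uv}>0$ on each edge $uv$, and it is \emph{unweighted} if all weights equal $1$. We write $n=|V|$ and $\deg(v)$ for the number of neighbours of $v$. The \emph{average degree} is $2|E|/n$, so it does not depend on the weights. The \emph{Laplacian matrix} $L_G$ is given by $(L_Gx)_v=\sum_{u:\,uv\in E}w_{uv}(x_v-x_u)$, and its eigenvalues are $0=\lambda_1(G)\le\cdots\le\lambda_n(G)$. We always assume that $G$ has an edge, and call $\lambda_2(G)/\lambda_n(G)$ its \emph{Laplacian eigenratio}. Put
\[
r(d):=\frac{d-2\sqrt{d-1}}{d+2\sqrt{d-1}}=\left(\frac{\sqrt{d-1}-1}{\sqrt{d-1}+1}\right)^2 .
\]
This function is increasing for $d\ge2$.

By the Alon--Boppana bound~\cite{Alon,Nilli}, an unweighted $d$-regular graph has $\lambda_2\le d-2\sqrt{d-1}+o_n(1)$. Non-bipartite Ramanujan graphs~\cite{LPS,Margulis} have all their nonzero Laplacian eigenvalues within $2\sqrt{d-1}$ of $d$, so their eigenratio is at least $r(d)$. Friedman's theorem~\cite{Friedman,Bordenave} says that random regular graphs do almost as well. In particular, for each integer $d\ge3$ and all large $n$ with $dn$ even, there is an unweighted $d$-regular graph on $n$ vertices with
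\begin{equation}\label{eq:friedman}
d-2\sqrt{d-1}-o_n(1)\le\lambda_2\le\lambda_n\le d+2\sqrt{d-1}+o_n(1).
\end{equation}
The subject of this paper is whether unequal degrees and unequal weights can give a larger eigenratio with the same number of edges.

\subsection{Spielman's conjecture and our results}

Batson, Spielman and Srivastava~\cite[Section~1.1]{BSS} expressed the belief that they cannot. This appears as a conjecture in Spielman's book~\cite{Spielman}. We use the quantifiers of~\cite{MTWZ}.

\begin{conjecture}[Spielman~\cite{Spielman}]\label{conj:spielman}
For each fixed rational $d\ge1$, every weighted graph $G$ with $n$ vertices and average degree $d$ satisfies $\lambda_2(G)/\lambda_n(G)\le r(d)+o_n(1)$.
\end{conjecture}

For large $d$ we have $1/r(d)=1+4/\sqrt d+O(1/d)$. It is proved in~\cite{BSS} that $\lambda_n/\lambda_2\ge1+2/\sqrt d-o_n(1)$. Srivastava and Trevisan~\cite{ST} obtained $1+(4-o_d(1))/\sqrt d$ for large graphs of large girth. Chen, Shi and Trevisan~\cite{CST} weakened the girth condition to a condition on short odd cycles, and proved an asymptotic Alon--Boppana bound for symmetric doubly stochastic matrices. Related bounds for adjacency eigenvalues of irregular or weighted graphs are due to Hoory~\cite{Hoory}, Jiang~\cite{Jiang}, and Polyanskii and Sadykov~\cite{PS}.

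The exact constant $r(d)$ was studied by Ma, Tang, Wang and Zheng~\cite{MTWZ}, for unweighted graphs. They proved the conjecture for regular graphs and for $d\le2$. They disproved it for $d=2+(k-2)/m$, where $3\le k\le9$ and $m$ is sufficiently large. They then asked for which $d>2$ it holds, and singled out the case of large $d$.

Our first result is a short extension of their construction. It turns their sequence of counterexamples into intervals.

\begin{theorem}\label{thm:counter}
Conjecture~\ref{conj:spielman} fails, already for connected unweighted graphs, for every rational
\[
d\in(2,\,2.39]\cup[2.4,\,2.44]\cup[2.5,\,2.54]\cup[8/3,\,2.67].
\]
\end{theorem}

Our main result is that the conjecture is true, in its weighted form, from $d=3$ onwards.

\begin{theorem}\label{thm:main}
For every real $d\ge3$ there is a constant $C_d$ such that the following holds. If $G$ is a weighted graph with $n$ vertices and average degree at most $d$, and $s$ is an integer with $2\le s\le n/16$, then
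\[
\frac{\lambda_s(G)}{\lambda_n(G)}\le\frac{d-2\sqrt{d-1}}{d+2\sqrt{d-1}}+C_d\,\frac{(\log\log(n/s))^2}{\log(n/s)} .
\]
In particular, Conjecture~\ref{conj:spielman} holds for every $d\ge3$.
\end{theorem}

By~\eqref{eq:friedman}, the constant $r(d)$ is best possible for every integer $d\ge3$. By Theorem~\ref{thm:counter}, the hypothesis $d\ge3$ cannot be weakened to $d\ge2.67$. Together with Remark~\ref{rem:two}, the theorem shows that the weighted conjecture holds for every positive integer $d$.

As in~\cite{MTWZ}, which builds on Nilli's proof~\cite{Nilli}, we compare a positive test vector with an oscillating counterpart. As in~\cite{ST,Jiang}, we build these from square roots of random walk probabilities and average over the starting vertex. Similar square roots relate entropy to spectral radius in~\cite{GMM}. Our walk runs on $G$ itself for a geometric time, so its distribution is almost harmonic. The classical ground state (or Doob) transform then removes the weights from the problem. What remains is to place an interval and a unit vector at each vertex, subject to one inequality per edge. Most of the work is in choosing the unit vectors, which replace the alternating signs that would suffice in a bipartite graph.

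\subsection{Spectral sparsifiers of the complete graph}

A weighted graph $G$ is an \emph{$\varepsilon$-sparsifier} of $K_n$ if $(1-\varepsilon)L_{K_n}\preceq L_G\preceq(1+\varepsilon)L_{K_n}$. The following is stated in~\cite[Conjecture~1]{CST}.

\begin{conjecture}[Srivastava--Trevisan~\cite{ST}]\label{conj:ST}
If $K_n$ has $\varepsilon$-sparsifiers of average degree $d$ for arbitrarily large $n$, then $\varepsilon\ge(2-o_d(1))/\sqrt d$.
\end{conjecture}

An $\varepsilon$-sparsifier of $K_n$ has eigenratio at least $(1-\varepsilon)/(1+\varepsilon)$. Hence Theorem~\ref{thm:main} proves Conjecture~\ref{conj:ST}, in a form that is sharp for each integer $d\ge3$.

\begin{corollary}\label{cor:sparsifier}
Fix $d\ge3$. Every $\varepsilon$-sparsifier of $K_n$ of average degree at most $d$ has
\[
\varepsilon\ge\frac{2\sqrt{d-1}}{d}-o_n(1).
\]
\end{corollary}

Chen, Shi and Trevisan~\cite{CST} showed that the cuts of $K_n$ can be approximated with error $(2\sqrt{2/\pi}+o(1))/\sqrt d$. They noted that Conjecture~\ref{conj:ST} would therefore separate cut sparsification of the complete graph from spectral sparsification. This separation is now unconditional.

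\subsection{Paper organization}

Section~\ref{sec:counter} contains the proof of Theorem~\ref{thm:counter}. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from a lemma about unweighted graphs, which is proved in Section~\ref{sec:vectors}. Section~\ref{sec:conclusion} describes what remains open.

\section{Counterexamples on intervals of average degrees}\label{sec:counter}

Let $H$ be a connected unweighted graph on $N$ vertices, let $m\ge2$, and attach $m-1$ leaves to each vertex of $H$. Call the result $H_m$. We recall its spectrum from~\cite[Section~2]{MTWZ}. Each Laplacian eigenvalue $\lambda$ of $H$ contributes the two roots
\[
\theta_\pm(\lambda)=\tfrac12\Bigl(m+\lambda\pm\sqrt{(m+\lambda)^2-4\lambda}\Bigr)
\]
of $\theta^2-(m+\lambda)\theta+\lambda$, and all other eigenvalues equal $1$. Both roots increase with $\lambda$, and $\theta_-<1<\theta_+$. So the eigenratio of $H_m$ is $\theta_-(\lambda_2(H))/\theta_+(\lambda_N(H))$. Define
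\[
Q_{k,m}:=\frac{\theta_-(k-2\sqrt{k-1})}{\theta_+(k+2\sqrt{k-1})}.
\]

\begin{lemma}\label{lem:leaves}
Let $k\ge3$ and $m\ge2$ be integers, and let $d$ be rational with $2+(k-2)/m\le d\le k$. If $r(d)<Q_{k,m}$, then Conjecture~\ref{conj:spielman} fails for connected unweighted graphs of average degree $d$.
\end{lemma}

\begin{proof}
Take $N$ large and even with $n:=(k-2)N/(d-2)$ an integer. Then $N\le n\le mN$. By~\eqref{eq:friedman} there is a $k$-regular graph $H$ on $N$ vertices such that $H_m$ has eigenratio at least $Q_{k,m}-o_N(1)$. Delete $mN-n$ leaves of $H_m$. The resulting graph is connected and has average degree $2+(k-2)N/n=d$.

It remains to see that deleting a leaf $v$ from a graph $F$ does not decrease the eigenratio. The matrix $L_F-(L_{F-v}\oplus0)$ is positive semidefinite of rank one. Hence the largest eigenvalue does not increase, and interlacing gives $\lambda_2(F)\le\lambda_3(L_{F-v}\oplus0)=\lambda_2(F-v)$.
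\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
We have $\theta_+(\lambda)\le m+\lambda$, and so $\theta_-(\lambda)\ge\lambda/(m+\lambda)$. Also $r(d)=(d-2)^2/(d+2\sqrt{d-1})^2\le(d-2)^2/(16(d-1))$. For $m\ge6$ it follows that
\[
Q_{3,m}\ge\frac{3-2\sqrt2}{m^2+6m+1}>\frac1{6(m^2+6m+1)}\ge\frac1{16m(m-1)}\ge r\Bigl(2+\frac1{m-1}\Bigr).
\]
Thus Lemma~\ref{lem:leaves} covers $[2+\frac1m,2+\frac1{m-1}]$ for each $m\ge6$, and hence all of $(2,11/5]$. Next, $Q_{4,7}=(7-4\sqrt3)/(7+4\sqrt3)=r(7/3)$, which covers $[16/7,7/3)$. Finally, each row of the following table covers the interval $[d_0,d_1]$, where $d_0=2+(k-2)/m$.
\[
\begin{array}{c|c|c|c|c}
(k,m)&d_0&d_1&10^5\,r(d_1)&10^5\,Q_{k,m}\\ \hline
(3,5)&11/5&2.25&<311&>325\\
(3,4)&9/4&2.30&<430&>451\\
(3,3)&7/3&2.39&<675&>678\\
(4,5)&12/5&2.44&<827&>832\\
(3,2)&5/2&2.54&<1157&>1173\\
(4,3)&8/3&2.67&<1626&>1636
\end{array}
\]
The union of these intervals is the set in the statement.
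\end{proof}

\section{\texorpdfstring{The case $d\ge3$}{The case d>=3}}\label{sec:main}

From now on $d\ge3$ is fixed, and
\[
q:=d-1,\qquad p:=\sqrt q,\qquad r:=r(d)=\Bigl(\frac{p-1}{p+1}\Bigr)^2,\qquad c_0:=\frac{q-1}{2p^3(p+1)^2}.
\]
The test vectors come from the next lemma, in which no edge weights appear.

\begin{lemma}\label{lem:vectors}
Let $(V,E)$ be a graph, let $o\in V$, and let $K:V\to(0,\infty)$. Suppose that every $v\ne o$ has a neighbour $u$ with $K_u>K_v$. Then there are a real function $f$ on $V$ and a function $g$ from $V$ to a Euclidean space such that
\begin{itemize}
\item[(a)] $|f_u-f_v|\le\|g_u-g_v\|$ for every edge $uv$;
\item[(b)] $\|g_v\|\le f_v$ and $\frac14\le K_vf_v^2\le2$ for every vertex $v$;
\item[(c)] $\displaystyle\sum_vK_v^2\bigl(\|g_v\|^2-rf_v^2\bigr)\le c_0\Bigl(dK_o+\sum_vK_v(\deg(v)-d)\Bigr)$.
\end{itemize}
\end{lemma}

For a real or vector-valued function $h$ on a weighted graph $G$, write $\|h\|^2=\sum_v\|h_v\|^2$ and $\cE(h)=\sum_{uv\in E}w_{uv}\|h_u-h_v\|^2$. Treating each coordinate separately gives $\cE(h)\le\lambda_n(G)\|h\|^2$. For a real function $K$ we have
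\[
\|K_uh_u-K_vh_v\|^2=K_uK_v\|h_u-h_v\|^2+(K_u-K_v)\bigl(K_u\|h_u\|^2-K_v\|h_v\|^2\bigr).
\]
Multiplying by $w_{uv}$ and summing gives the ground state identity
\begin{equation}\label{eq:ground}
\cE(Kh)=\sum_{uv\in E}w_{uv}K_uK_v\|h_u-h_v\|^2+\sum_v(L_GK)_v\,K_v\|h_v\|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:vectors}]
Scale the weights so that $\lambda_n=1$, and put $L=L_G$ and $\ell=\log(n/s)$. We may assume that $\lambda_s>r$. By enlarging $C_d$, we may also assume that $\ell$ is large. Set
\[
\eta:=\frac{16(\log\ell)^2}{\ell}\le1 .
\]
We must show that $\lambda_s-r=O_d(\eta)$.

Every diagonal entry of $L$ is at most $\lambda_n=1$, so $P:=I-L$ is a symmetric stochastic matrix. Hence so is
\[
R:=\eta(\eta I+L)^{-1}=\sum_{j\ge0}\frac{\eta}{(1+\eta)^{j+1}}P^j .
\]
Moreover, $R_{ov}>0$ exactly when $o$ and $v$ lie in the same component.

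\medskip
\noindent\underline{\textbf{One pair of test vectors for each root.}}
Fix $o\in V$ and let $K_v=R_{ov}$. Since $LR=\eta(I-R)$, we have $(LK)_o\le\eta$ and $(LK)_v=-\eta K_v$ for $v\ne o$. In particular, every $v\neq o$ in the component of $o$ has a neighbour $u$ with $K_u>K_v$. Apply Lemma~\ref{lem:vectors} to this component, extend $f$ and $g$ by zero, and put $x^o=Kf$ and $y^o=Kg$. By~\eqref{eq:ground}, (a) and (b),
\[
\cE(x^o)-\cE(y^o)\le\sum_v(LK)_v\,K_v\bigl(f_v^2-\|g_v\|^2\bigr)\le2\eta .
\]
Since $\cE(y^o)\le\|y^o\|^2$, property (c) gives
\[
\cE(x^o)\le r\|x^o\|^2+2\eta+c_0dR_{oo}+c_0\sum_vR_{ov}(\deg(v)-d).
\]
Now sum over $o$. The last terms add up to $c_0\sum_v(\deg(v)-d)\le0$. Also
\[
\tr R=\sum_i\frac{\eta}{\eta+\lambda_i}\le s+\frac{\eta n}{r}=O_d(\eta n),
\]
because $s=ne^{-\ell}$. Let $X$ be the matrix with columns $x^o$, and write $\|\cdot\|_F$ for the Frobenius norm. We have shown that
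\begin{equation}\label{eq:energy}
\sum_o\cE(x^o)\le r\|X\|_F^2+O_d(\eta n).
\end{equation}
By (b), $\frac14R_{ov}\le X_{vo}^2\le2R_{ov}$. In particular $\|X\|_F^2\ge n/4$.

\medskip
\noindent\underline{\textbf{The test vectors are localized.}}
Put $\tau=e^{-\ell/2}$. We show that
\begin{equation}\label{eq:small}
\sum_{(o,v):\,R_{ov}<\tau}R_{ov}=O_d(n/\ell).
\end{equation}
Let $W_0,W_1,\dots$ be the Markov chain with transition matrix $P$ and uniform starting vertex, so that every $W_j$ is uniform. Let $J$ be independent of the chain, with $\Pr(J=j)=\eta(1+\eta)^{-j-1}$. The left side of~\eqref{eq:small} equals $n\Pr(R_{W_0W_J}<\tau)$.

Let $j_0=\lfloor\ell/(8\log\ell)\rfloor$ and $U=\{v:\deg(v)\le\ell^2-1\}$. Then
\[
\Pr(J>j_0)\le e^{-\eta(j_0+1)/2}\le\frac1\ell,
\qquad
\Pr(W_j\notin U\text{ for some }j\le j_0)\le\frac{(j_0+1)d}{\ell^2-1}=O_d(1/\ell).
\]
If neither event occurs, then $W_J$ lies in the ball of radius $j_0$ around $W_0$ in $G[U]$. This ball has at most $\ell^{2j_0}\le e^{\ell/4}$ vertices. So the probability that $W_J$ lies in it and $R_{W_0W_J}<\tau$ is at most $\tau e^{\ell/4}=e^{-\ell/4}$. This proves~\eqref{eq:small}.

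\medskip
\noindent\underline{\textbf{Conclusion.}}
Write $X=X'+X''$, where $X'$ keeps the entries with $R_{ov}\ge\tau$. Then $|X'_{vo}|\le\sqrt{2/\tau}\,R_{ov}$, so $X'$ has operator norm at most $\sqrt{2/\tau}$. Let $\Pi$ be the orthogonal projection onto the span of the first $s-1$ vectors of an orthonormal eigenbasis of $L$. By~\eqref{eq:small},
\[
\|\Pi X\|_F^2\le2\|\Pi X'\|_F^2+2\|X''\|_F^2\le\frac{4s}{\tau}+O_d(n/\ell)=O_d(\eta n).
\]
On the other hand, $\sum_o\cE(x^o)\ge\lambda_s\bigl(\|X\|_F^2-\|\Pi X\|_F^2\bigr)$. Comparing with~\eqref{eq:energy} and using $\lambda_s\le1$, we get $(\lambda_s-r)\|X\|_F^2=O_d(\eta n)$. Since $\|X\|_F^2\ge n/4$, the theorem follows.
\end{proof}

\begin{remark}\label{rem:two}
The case $d\le2$, treated in~\cite{MTWZ} for unweighted graphs, also holds with weights. We may assume that $G$ is connected, so it is a tree with at most one extra edge. Scale so that $\lambda_n=1$. The total weight at each vertex is then at most $1$. Some union $S$ of branches at a centroid of the tree has $(n-1)/3\le|S|\le2n/3$, and the edges leaving $S$ have total weight at most $2$. Testing with the centred indicator of $S$ gives $\lambda_2\le2n/(|S|(n-|S|))=O(1/n)$.
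\end{remark}

\section{Construction of the test vectors}\label{sec:vectors}

This section proves Lemma~\ref{lem:vectors}. We first reduce it to a labelling problem, and then solve that problem separately for small and for large $d$.

\subsection{Preparation}

Order the vertices by decreasing $K$, breaking ties arbitrarily. The neighbours of $v$ that precede it are its \emph{parents}. By hypothesis $o$ comes first, and every other vertex has at least one parent. For $v\ne o$ define
\[
\Delta_v:=\sum_{u\text{ parent of }v}\Bigl(1+\frac{K_u}{K_v}\Bigr)-d .
\]
Each summand is at least $2$, so $\Delta_v\ge1-q$. Every edge $uv$ contributes $K_u+K_v$ to exactly one of the numbers $K_v\Delta_v$. Therefore
\begin{equation}\label{eq:count}
\sum_{v\ne o}K_v\Delta_v=dK_o+\sum_vK_v(\deg(v)-d).
\end{equation}
We also put
\[
\kappa_v:=K_v^{-1/2},\qquad M:=q-2p-1,\qquad \Phi(B):=\frac{2p^3}{q-1}(1-pB)(p-B).
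\]
Note that $M\le0$ exactly when $p\le1+\sqrt2$, that is, when $d\le4+2\sqrt2$.

\begin{definition}
A \emph{good labelling} assigns to each vertex $v$ a number $z_v>0$, a number $B_v\in[0,1)$ and a unit vector $\xi_v$, with $z_o=\kappa_o$ and $B_o=1/p$, such that every $v\ne o$ satisfies:
\begin{itemize}
\item[(L1)] $1\le K_vz_v^2\le2$, and $z_u\le z_v$ for each parent $u$ of $v$;
\item[(L2)] $K_vz_v^2\,\Phi(B_v)\le\Delta_v$;
\item[(L3)] $\dfrac14\|\xi_u-\xi_v\|^2\ge\dfrac{B_v}{1-B_v}\Bigl(\dfrac{z_v}{z_u}-1\Bigr)$ for each parent $u$ of $v$.
\end{itemize}
\end{definition}

One should think of $v$ as carrying the interval $[B_vz_v,z_v]$. Its midpoint will be $f_v$ and its radius will be $\|g_v\|$.

\begin{lemma}\label{lem:reduction}
If a good labelling exists, then the conclusion of Lemma~\ref{lem:vectors} holds.
\end{lemma}

\begin{proof}
Put $f_v=\frac12(1+B_v)z_v$ and $g_v=\frac12(1-B_v)z_v\xi_v$. Property (b) follows from (L1). Factoring a difference of squares gives
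\[
\|g_v\|^2-rf_v^2=\frac{z_v^2(1-pB_v)(p-B_v)}{(p+1)^2}=c_0z_v^2\,\Phi(B_v).
\]
So (c) follows from (L2), \eqref{eq:count} and $\Phi(B_o)=0$.

For (a), let $u$ be a parent of $v$, and put $T=z_v/z_u\ge1$ and $\sigma=\frac14\|\xi_u-\xi_v\|^2\le1$. Then
\[
z_u^{-2}\bigl(\|g_u-g_v\|^2-(f_u-f_v)^2\bigr)=\sigma T(1-B_u)(1-B_v)-(T-1)(TB_v-B_u).
\]
The right side is affine in $B_u$, so it suffices to show that it is nonnegative at $B_u=0$ and at $B_u=1$. At $B_u=0$ this is (L3). At $B_u=1$ it equals $(T-1)(1-TB_v)$, and (L3) with $\sigma\le1$ gives $TB_v\le1$.
\end{proof}

The next lemma chooses unit vectors greedily. It allows a vertex to be antipodal to one parent, or to compromise between several.

\begin{lemma}\label{lem:greedy}
Suppose that a real number $\pi_{uv}\le1$ is given for each vertex $v$ and each parent $u$ of $v$. Suppose also that $\pi_{uv}+\pi_{u'v}\le1$ whenever $u,u'$ are distinct parents of $v$. Then there are unit vectors $\chi_v$ with $\frac14\|\chi_u-\chi_v\|^2\ge\pi_{uv}$ for all these pairs.
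\end{lemma}

\begin{proof}
Choose $\chi_o$ arbitrarily and treat the other vertices in order. Let $u$ be a parent of $v$ for which $\pi_{uv}$ is largest. Put $\theta=\max\{0,2\pi_{uv}-1\}$ and $\chi_v=-\theta\chi_u+\sqrt{1-\theta^2}\,e_v$, where $e_v$ is a unit vector orthogonal to all earlier vectors. Then $\frac14\|\chi_u-\chi_v\|^2=\frac12(1+\theta)\ge\pi_{uv}$. For any other parent $u'$,
\[
\tfrac14\|\chi_{u'}-\chi_v\|^2\ge\tfrac12(1-\theta)=\min\{\tfrac12,\,1-\pi_{uv}\}\ge\pi_{u'v}.\qedhere
\]
\end{proof}

\subsection{\texorpdfstring{Proof of Lemma~\ref{lem:vectors} for $3\le d\le4+2\sqrt2$}{Proof for small d}}

Here $M\le0$. We choose $z_v$ and $B_v$ so that (L1) and (L2) hold and
\begin{equation}\label{eq:sum}
\sum_{u\text{ parent of }v}\Bigl(\frac{z_v}{z_u}-1\Bigr)\le\frac1{B_v}-1\qquad(v\ne o).
\end{equation}
The right sides of (L3) at $v$ are then nonnegative and sum to at most $1$, so Lemma~\ref{lem:greedy} supplies the vectors $\xi_v$.

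Write $T_{uv}=\kappa_v/\kappa_u$, so that $\sum_u(1+T_{uv}^2)=\Delta_v+d$, where $u$ runs over the parents of $v$. Since $1+T^2+M-2p(T-1)=(T-p)^2\ge0$ and $M\le0$, we have
\begin{equation}\label{eq:amgm}
2p\sum_u(T_{uv}-1)\le\Delta_v+d+M=\Delta_v+2q-2p .
\end{equation}
For $\Delta\ge1-q$, let $B(\Delta):=2p/(2q+\Delta)\in(0,1)$. Substitution gives
\begin{equation}\label{eq:phi-small}
\Phi(B(\Delta))=\frac{2q^2\Delta(2q-2+\Delta)}{(q-1)(2q+\Delta)^2}
=\Delta-\frac{\Delta^2\bigl((q-1)(2q+\Delta)-2q\bigr)}{(q-1)(2q+\Delta)^2}.
\end{equation}
Since $q\ge2$, this shows that $\Phi(B(\Delta))\le\Delta$ for $\Delta\ge0$. If $q\ge5/2$, the same holds for all $\Delta\ge1-q$, because $q^2-1\ge2q$.

\smallskip
\noindent\underline{\textit{Case 1: $q\ge5/2$.}}
Take $z_v=\kappa_v$ and $B_v=B(\Delta_v)$. Then (L1) is clear, (L2) has just been checked, and~\eqref{eq:sum} is~\eqref{eq:amgm}.

\smallskip
\noindent\underline{\textit{Case 2: $2\le q<5/2$.}}
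Let $a=(q+1)/(2p)$. Then $1<a^2<5/4$ and $p<8/5$. We treat the vertices in order, maintaining $\kappa_v\le z_v\le a\kappa_v$.

Suppose first that $\Delta_v<0$. Since $d<4$, the vertex $v$ has exactly one parent $u$. Put $t=K_u/K_v$, so that $\Delta_v=t-q$ and $1\le t<q$. Define
\[
z_v=\frac{t+q}{2p}\,\kappa_u,\qquad B_v=B(\Delta_v)=\frac{2p}{t+q}.
\]
The ratio $z_v/\kappa_v=(t+q)/(2p\sqrt t)$ decreases from $a$ to $1$ as $t$ runs over $[1,q]$, and $z_v\ge a\kappa_u\ge z_u$. So (L1) holds. Also $z_v/z_u\le z_v/\kappa_u=1/B_v$, which is~\eqref{eq:sum}. Finally, by~\eqref{eq:phi-small},
\begin{equation}\label{eq:three}
\Delta_v-K_vz_v^2\,\Phi(B_v)=(t-q)-\frac{q(t-q)(t+q-2)}{2(q-1)t}=\frac{(q-2)(t-q)^2}{2(q-1)t}\ge0 .
\end{equation}

Suppose now that $\Delta_v\ge0$. Let $z_v$ be the largest of $\kappa_v$ and the values $z_u$ at the parents of $v$. Then $A:=z_v/\kappa_v$ lies in $[1,a]$, and (L1) holds. Take $B_v=B(\Delta_v/A^2)$, so that (L2) holds. Condition~\eqref{eq:sum} now reads
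\begin{equation}\label{eq:sumA}
2pA^2\sum_u\Bigl(\frac{z_v}{z_u}-1\Bigr)\le\Delta_v+(2q-2p)A^2 .
\end{equation}
Note that $z_v/z_u\le AT_{uv}$. If $A=1$, then~\eqref{eq:sumA} follows from~\eqref{eq:amgm}. If $A>1$, then some parent $u_0$ has $z_{u_0}=z_v$ and contributes nothing to the left side. We are done if there is no other parent. Each other parent $u$ contributes at most
\[
2pA^2(AT_{uv}-1)\le1+T_{uv}^2-\delta,\qquad\text{where }\delta:=1+2pA^2-qA^6 .
\]
Here $\delta=1-pA^2(pA^4-2)\ge0$, because $pA^2\le2$ and $pA^4\le5/2$. Since $1+T_{u_0v}^2\ge2$, the left side of~\eqref{eq:sumA} is at most
\[
\Delta_v+d-2-\delta=\Delta_v+(2q-2p)A^2+q(A^6-2A^2+1)-2 .
\]
For $1\le A^2\le5/4$ we have $A^6-2A^2+1<1/2$, and~\eqref{eq:sumA} follows. \qed

\subsection{\texorpdfstring{Proof of Lemma~\ref{lem:vectors} for $d>4+2\sqrt2$}{Proof for large d}}

Now $p>1+\sqrt2$, so $q>2p+1$ and $M>0$. The greedy vectors of two parents may be antipodal, and for large $d$ a compromise between them costs too much. We therefore add a second family of unit vectors. These depend only on $\kappa_v$, and they change sign when $\kappa_v$ is multiplied by $p$. Set
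\[
c:=\frac{11(p-1)^2}{7(p-1)^2+11},\qquad k:=\frac7{12p(p-1)},\qquad\gamma:=k\bigl((p-1)^2-c\bigr).
\]
Then $0<c<11/7$ and $0<\gamma<1$.

\begin{lemma}\label{lem:wave}
There are unit vectors $\psi_v$ such that, whenever $T=\kappa_v/\kappa_u\ge1$,
\[
\tfrac14\|\psi_u-\psi_v\|^2\ge1-\frac{(T-p)^2}{(p-1)^2-c}.
\]
\end{lemma}

\begin{proof}
Let $b=\log p$. On $[0,b]$ define
\[
\zeta(x)=\frac{\sinh(b/2-x)}{\sinh(b/2)},\qquad\varrho(x)=\frac{3\zeta(x)-\zeta(x)^3}2 .
\]
Then $\varrho(0)=1$, $\varrho(b-x)=-\varrho(x)$ and $\varrho'(0)=\varrho'(b)=0$. The rule $\varrho(x+b)=-\varrho(x)$ extends $\varrho$ to an even $C^1$ function on $\R$. Hence $\varrho(x)=\sum_{j\ge1\text{ odd}}a_j\cos(j\pi x/b)$.

On $[0,b]$, the function $\varrho$ is a linear combination of $\sinh(b/2-x)$ and $\sinh(3(b/2-x))$, so $\varrho''''-10\varrho''+9\varrho=0$. Multiply this by $\cos\omega x$, where $\omega=j\pi/b$ with $j$ odd, and integrate by parts. The result is
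\[
(\omega^4+10\omega^2+9)\int_0^b\varrho(x)\cos\omega x\,dx=\varrho'''(0+)+\varrho'''(b-).
\]
So all the $a_j$ have the same sign. They sum to $\varrho(0)=1$, so they are positive. The matrix with entries $\varrho(\log\kappa_u-\log\kappa_v)$ is therefore positive semidefinite with unit diagonal, and we let it be the Gram matrix of the $\psi_v$. By the definition of $c$, it remains to prove that for $T\ge1$,
\begin{equation}\label{eq:wave}
\frac{1+\varrho(\log T)}2\le\Bigl(1+\frac{11}{7(p-1)^2}\Bigr)\frac{(T-p)^2}{(p-1)^2}.
\end{equation}

For $T=1$ and for $T\ge q$ the right side exceeds $1$. For $p\le T\le q$, replacing $T$ by $q/T$ preserves the left side and does not increase $|T-p|$. So let $1<T\le p$, and put
\[
h=\frac{T+1}{2T},\qquad\alpha=\frac{T-1}{p-1}\in(0,1].
\]
We have $\zeta(\log T)=(p/T-T)/(p-1)$, and so $\frac12(1+\zeta)=h(1-\alpha)$. Since $\frac12(1+\varrho)=\frac14(1+\zeta)^2(2-\zeta)$, the left side of~\eqref{eq:wave} is $(1-\alpha)^2F$, where $F=h^2(3-2h(1-\alpha))$. Thus we need $(p-1)^2(F-1)\le11/7$.

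If $T\le7/2$, the AM--GM inequality gives
\[
F-1=2h^3\alpha-(1-h)^2(1+2h)\le\frac{h^6\alpha^2}{(1-h)^2(1+2h)}=\frac{(T+1)^6}{16T^3(2T+1)}\cdot\frac1{(p-1)^2}.
\]
The logarithm of the first factor on the right is convex in $\log T$, since its second derivative is $6T/(1+T)^2-2T/(1+2T)^2$. The factor equals $4/3$ at $T=1$ and $1.513\ldots$ at $T=7/2$, so it is less than $11/7$.

If $T\ge7/2$, then $h\le9/14$, and hence $h^3\ge3h^2-1$. Write $F-1=(3h^2-1)-2h^3(1-\alpha)$. This is nonpositive if $3h^2\le1$. Otherwise
\[
F-1\le(3h^2-1)(2\alpha-1)\le(3h^2-1)\alpha^2=\frac{6-(T-4)^2+3/T^2}{4(p-1)^2}\le\frac{25}{16(p-1)^2},
\]
and $25/16<11/7$.
\end{proof}

For $1-q\le\Delta\le2p(p+1)$ define
\[
\beta(\Delta):=\frac{2p(p+1)-\Delta}{2p(q-1)+2\Delta},\qquad
B^*(\Delta):=\frac{\beta(\Delta)}{1+\beta(\Delta)}=\frac{2p(p+1)-\Delta}{2q(p+1)+\Delta}.
\]
The function $\beta$ is nonnegative and decreasing. With $Y=2q(p+1)+\Delta$, we have $1-pB^*=(p+1)\Delta/Y$ and $p-B^*=(p+1)(2p(q-1)+\Delta)/Y$. It follows that
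\begin{equation}\label{eq:phi-large}
\Delta-\Phi(B^*(\Delta))=\frac{\Delta^2}{Y^2}\Bigl(\Delta+\frac{2q(q-p-2)}{p-1}\Bigr)\ge0,
\end{equation}
where we used $q-p-2>p-1$ and $\Delta\ge1-q$. The following two claims verify the hypotheses of Lemma~\ref{lem:greedy}.

\begin{claim}\label{cl:one}
Let $T\ge1$, $m\in\{0,2\}$ and $\Delta=T^2-q+m\le2p(p+1)$. Then
\[
\beta(\Delta)(T-1)+k\bigl((T-p)^2+cm/2\bigr)\le1 .
\]
\end{claim}

\begin{proof}
Put $y=T-p$ and $H=p+1+\Delta/(p(p-1))>0$. Then $\Delta=y^2+2py+m$, and
\[
1-\beta(\Delta)(T-1)=\frac{y^2(3p+1+y)+m(p+1+y)}{2p(p-1)H}.
\]
So the claim is equivalent to
\begin{equation}\label{eq:one}
y^2\bigl(3p+1+y-\tfrac76H\bigr)+m\bigl(p+1+y-\tfrac7{12}cH\bigr)\ge0 .
\end{equation}

Suppose that $y\le0$. Then $\Delta\le2$, so $H\le p+1+2/(p(p-1))\le p+\frac85$. The same bound on $\Delta$ gives
\[
H\le(p+1)\Bigl(1+\frac2{p(q-1)}\Bigr)\le(p+1)\Bigl(1+\frac{11}{7(p-1)^2}\Bigr)=\frac{11(p+1)}{7c}.
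\]
As $y\ge1-p$, the first bracket in~\eqref{eq:one} is at least $2p+2-\frac76(p+\frac85)\ge2$. The second is at least $y+\frac1{12}(p+1)\ge y+\frac14$. Now~\eqref{eq:one} follows, because $2y^2+m(y+\frac14)\ge0$ for $m\in\{0,2\}$.

Suppose that $y\ge0$. Then $y\le y_1$, where $y_1>0$ is the value at which $\Delta=2p(p+1)$. Since $q\ge p+3$, we have $y_1\ge2$. Both brackets in~\eqref{eq:one} are concave in $y$, and we have seen that they are positive at $y=0$. So it suffices to check that they are nonnegative at $y_1$, where $H=(p+1)^2/(p-1)$. For the first bracket,
\[
\tfrac76H\le\tfrac76(1+\sqrt2)(p+1)\le3p+3\le3p+1+y_1 .
\]
For the second it is enough that $\frac7{12}cH\le p+3$. With $x=p-1$ this reads $77x(x+2)^2\le12(x+4)(7x^2+11)$, or $7x^3+(28x^2-176x+528)\ge0$. The quadratic in parentheses has negative discriminant, so this holds.
\end{proof}

\begin{claim}\label{cl:two}
Let $T_1,T_2\ge1$ and $\Delta=T_1^2+T_2^2+1-q\le2p(p+1)$. Put $D=(T_1-p)^2+(T_2-p)^2$. Then
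\[
\beta(\Delta)(T_1+T_2-2)+kD\le1+\gamma .
\]
\end{claim}

\begin{proof}
Write $\beta=\beta(\Delta)$, and let $\Sigma$ denote the left side. Expanding $D$ gives
\begin{equation}\label{eq:D}
2p(T_1+T_2-2)+D=\Delta+2p(p-1)+M .
\end{equation}

Suppose that $\beta\le2kp$. By~\eqref{eq:D}, for fixed $\Delta$ the quantity $\Sigma$ is a nonincreasing function of $T_1+T_2$. Replace $(T_1,T_2)$ by $(T,1)$, where $T^2=T_1^2+T_2^2-1$. This preserves $\Delta$. It does not increase $T_1+T_2$, since $(T_1+T_2-1)^2-T^2=2(T_1-1)(T_2-1)\ge0$. For the pair $(T,1)$, the assertion is Claim~\ref{cl:one} with $m=2$.

Suppose that $\beta>2kp$. Put
\[
\nu=(p-1)\beta,\qquad x=\frac{\Delta}{2p(p-1)},\qquad M_0=\frac{M}{2p(p-1)},\qquad\mu=\frac2{p+1}.
\]
Then $\nu=(1-(1-\mu)x)/(1+\mu x)$, with $1+\mu x>0$. By~\eqref{eq:D} and $D\ge0$, we have $\Sigma\le\nu(1+x+M_0)$. Since $c<2$, we also have $\gamma\ge kM=\frac76M_0$. Therefore
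\begin{align*}
(1+\mu x)(\Sigma-1-\gamma)&\le(1+\mu x)\Bigl(\nu(1+x)-1+M_0\bigl(\nu-\tfrac76\bigr)\Bigr)\\
&=-(1-\mu)x^2-M_0\Bigl(\tfrac16+\bigl(1+\tfrac\mu6\bigr)x\Bigr)
\le\Bigl(\tfrac32M_0\bigl(1+\tfrac\mu6\bigr)^2-(1-\mu)\Bigr)x^2 .
\end{align*}
The last step uses $M_0>0$ and $-\frac16-t\le\frac32t^2$. The final coefficient of $x^2$ is nonpositive exactly when $M(3p+4)^2\le12p(p+1)(p-1)^2$. This holds, because the right side minus the left side equals $3p^2(p-3)^2+2p^2+68p+16$.
\end{proof}

We can now define the labelling. Take $z_v=\kappa_v$, so that (L1) holds. For $v\ne o$ take $B_v=B^*(\min\{\Delta_v,2p(p+1)\})$, so that (L2) holds by~\eqref{eq:phi-large}.

If $\Delta_v\ge2p(p+1)$, then $B_v=0$ and (L3) holds at $v$ for any choice of vectors. In that case set $\pi_{uv}=0$ for all parents $u$. Otherwise, with $T_{uv}=\kappa_v/\kappa_u$, set
\[
\pi_{uv}=\frac{\beta(\Delta_v)(T_{uv}-1)+k(T_{uv}-p)^2-\gamma}{1-\gamma}.
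\]
We have $\Delta_v\ge T_{uv}^2-q$ for each parent $u$, and $\Delta_v\ge T_{uv}^2+T_{u'v}^2+1-q$ for distinct parents $u,u'$. Since $\beta$ is decreasing, Claim~\ref{cl:one} with $m=0$ gives $\pi_{uv}\le1$, and Claim~\ref{cl:two} gives $\pi_{uv}+\pi_{u'v}\le1$. Let $\chi_v$ and $\psi_v$ be given by Lemmas~\ref{lem:greedy} and~\ref{lem:wave}, and put
\[
\xi_v=\bigl(\sqrt\gamma\,\psi_v,\ \sqrt{1-\gamma}\,\chi_v\bigr).
\]
These are unit vectors. If $\Delta_v<2p(p+1)$ and $u$ is a parent of $v$, then
\[
\tfrac14\|\xi_u-\xi_v\|^2\ge\gamma-k(T_{uv}-p)^2+(1-\gamma)\pi_{uv}=\beta(\Delta_v)(T_{uv}-1),
\]
which is (L3). So the labelling is good. By Lemma~\ref{lem:reduction}, this finishes the proof of Lemma~\ref{lem:vectors}, and with it the proof of Theorem~\ref{thm:main}. \qed

\section{Concluding remarks}\label{sec:conclusion}

Conjecture~\ref{conj:spielman} is now decided, with or without weights, for every rational $d$ outside the interval $(2.39,3)$. It is true for $d\le2$, false for $2<d\le2.39$, and true for $d\ge3$. Inside the remaining interval we have only the counterexamples of Theorem~\ref{thm:counter}, so the classification requested in~\cite{MTWZ} is not complete.

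\begin{problem}
Determine the infimum $d^*$ of the numbers $d_0$ such that Conjecture~\ref{conj:spielman} holds for all rational $d\ge d_0$.
\end{problem}

\noindent Our results give $2.67\le d^*\le3$. The number $3$ enters the proof through the factor $q-2$ in~\eqref{eq:three}, and we do not claim that $d^*=3$. We also do not determine the best constant in Theorem~\ref{thm:main} when $d>3$ is not an integer.

\end{document}
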